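\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\X}{\mathbf X}
\newcommand{\mF}{\mathcal F}
\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
\newcommand{\mW}{\mathcal W}

\begin{document}

\title{\textbf{Infinite-dimensional KAM tori for autonomous\\ quasi-linear perturbations of KdV}}
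\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We consider quasi-linear Hamiltonian perturbations of KdV on the circle, with an arbitrary smooth density $f(x,u,u_x)$ vanishing to order five. We show that linearly stable quasi-periodic solutions bifurcate from \emph{every} finite set of Fourier modes. The tori so obtained, when of dimension at least two, are limits of non-resonant invariant tori of \emph{infinite} dimension.

\tableofcontents

\section{Introduction and main results}

This paper is about invariant tori, of finite and infinite dimension, for the equation
\begin{equation}\label{kdv}
u_t+u_{xxx}-6uu_x-\pa_x\big\{(\pa_uf)(x,u,u_x)-\pa_x\big((\pa_{u_x}f)(x,u,u_x)\big)\big\}=0,
\qquad x\in\T:=\R/2\pi\Z .
\end{equation}
On the space $C_0^\infty$ of real smooth functions with zero average it reads $u_t=\pa_x\nabla H(u)$, where
\[
H(u)=\frac1{2\pi}\int_\T F(x,u,u_x)\,dx,\qquad F:=\tfrac12u_x^2+u^3+f(x,u,u_x).
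\]
Our only assumption is
\begin{equation}\label{hyp}
f\in C^\infty(\T\times\R^2;\R),\qquad f(x,u,u_x)=O\big((|u|+|u_x|)^5\big).
\end{equation}
Thus the perturbation may contain $u_{xxx}$, it need not preserve the momentum, and no external parameter is available.

\smallskip

Kuksin \cite{Ku} and Kappeler--P\"oschel \cite{KaP} proved that finite-gap tori of KdV survive semilinear perturbations. The quasi-linear equation \eqref{kdv} was first treated by Baldi, Berti and Montalto \cite{BBM}. They construct small, linearly stable, quasi-periodic solutions localized near a set of tangential sites
\begin{equation}\label{sites}
S^+=\{j_1,\dots,j_\nu\}\subset\N:=\{1,2,\dots\},\qquad S=S^+\cup(-S^+),
\end{equation}
under three restrictions. The quintic part of $f$ must be independent of $x$. No three elements of $S$ may have sum zero (condition $(\mathtt S1)$). No four elements of $S$ with nonzero sum may have the sum of their cubes equal to the cube of their sum (condition $(\mathtt S2)$). Giuliani \cite{Gi} allowed cubic and quartic densities, for generic sites, and removed $(\mathtt S1)$, but kept the other two restrictions. Berti, Kappeler and Montalto \cite{BKM} proved the persistence of large finite-gap tori under perturbations $\e f$. There the actions range in a fixed compact subset of the open orthant, so the bifurcation from the origin is not covered.

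Infinite-dimensional tori were first obtained for equations with infinitely many external parameters, see P\"oschel \cite{Po} and Bourgain \cite{Bo}. Corsi, Montalto and Procesi \cite{CMP} found almost periodic response solutions of a forced quasi-linear Airy equation. Without parameters, such tori were constructed for NLS by Bernier, Gr\'ebert and Robert \cite{BGR}, and in full dimension by Bernier and Procesi \cite{BP}. The results closest to ours are those of Wu and Yuan \cite{WY}, for $u_t+u_{xxx}=\pa_x(2u^3+u^5)$, and of Huang \cite{Hu}, for generalized Benjamin--Ono equations. In these last four works the equation is semilinear and invariant under translations.

\smallskip

Our first result removes the three restrictions of \cite{BBM}.

\begin{theorem}\label{thm1}
Assume \eqref{hyp}, and let $S^+$ in \eqref{sites} be any finite nonempty set. There is a measurable set $\mathcal C\subset\R^\nu_+$, with density one at the origin in $\R_+^\nu$, such that for $\xi\in\mathcal C$ equation \eqref{kdv} has a linearly stable quasi-periodic solution $U_\xi(\om t,x)$, with $U_\xi$ smooth, $\om$ diophantine, and
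\begin{equation}\label{form}
U_\xi(\ph,x)=\sum_{i=1}^\nu2\sqrt{\xi_i}\cos(\ph_i+j_ix)+o(\sqrt{|\xi|}),\qquad \om_i=j_i^3-6\xi_i/j_i .
\end{equation}
The remainder is $o(\sqrt{|\xi|})$ in every Sobolev norm.
\end{theorem}

Our second and main result passes to infinitely many frequencies. We give $\T^\N$ the product topology.

\begin{theorem}\label{thm2}
If $\nu\ge2$, the set $\mathcal C$ can be chosen with the following property. For every $\xi\in\mathcal C$, $s\ge0$, $\eta>0$ and every infinite set $\mathcal J\subset\N$, there are a continuous injective map $U_\infty:\T^\N\to C_0^\infty$ and a rationally independent sequence $\om^\infty\in\R^\N$ such that:
\begin{itemize}
\item[(i)] $t\mapsto U_\infty(\ph+\om^\infty t)$ solves \eqref{kdv} for every $\ph\in\T^\N$;
\item[(ii)] $\sup_\ph\|U_\infty(\ph)-U_\xi(\ph_1,\dots,\ph_\nu)\|_{H^s}+\max_{i\le\nu}|\om_i^\infty-\om_i|\le\eta$;
\item[(iii)] $\om_k^\infty/j_k^3$ has a positive limit, for some sites $j_{\nu+1}<j_{\nu+2}<\cdots$ in $\mathcal J$.
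\end{itemize}
In particular, for every $f$ satisfying \eqref{hyp}, equation \eqref{kdv} has arbitrarily small smooth solutions which are almost periodic and not quasi-periodic in time.
\end{theorem}

We add a few comments.
\begin{enumerate}
\item The sites excluded in \cite{BBM,Gi} carry true resonances. For $S^+=\{1,5,7,8\}$, the integers $1,5,9,-7,-8$ have zero sum and zero sum of cubes, so a quintic term can force the normal mode $9$ resonantly. When $f$ depends on $x$, only the relation between the cubes is needed for this.
\item We know of no earlier construction of infinite-dimensional tori for non-integrable autonomous quasi-linear perturbations of KdV. Theorem \ref{thm2} seems to be new for semilinear densities $f(x,u)$ as well.
\item Linear stability has the same meaning as in \cite{BBM}. The linearized equation is reducible, and its solutions are bounded apart from a linear drift along the torus, see section \ref{sec:data}.
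\item The additional sites in Theorem \ref{thm2} are selected by the proof and form a sparse set. We do not obtain tori of full dimension, nor the persistence of typical infinite-gap tori asked for in \cite[Problem 4.2]{HK}. We also do not track finite differentiability, whereas \cite{BBM} allows $f\in C^q$.
\end{enumerate}

The proof has the following main steps.

\smallskip\noindent
{\it From formal to true solutions.}
The torus and the transformations which reduce its linearized operator are treated as a single unknown. One Nash--Moser theorem (section \ref{sec:NM}) turns any formal power series solution into a family of true solutions. Its losses are irrelevant, because the initial error is flat; compare \cite{EFK} in finite dimension. The changes of space and time variables are those of \cite{Airy}, and the use of isotropy in the tangential directions follows \cite{BB}.

\smallskip\noindent
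{\it Bifurcation from the origin.}
We do not remove the quintic terms by a Birkhoff normal form. At amplitude $\e$ they perturb the linearized operator by $O(\e^3)$, while a resonant divisor costs only $\e^{-2}$. Hence formal series exist for all sites (section \ref{sec:origin}).

\smallskip\noindent
{\it Adding a site.}
As in \cite{Po,BBi,BGR,BP,WY,Hu}, we excite new modes one after another. In terms of the action $I_j$, the self-interaction of a mode $j$ is $-3I_j^2$ for KdV, while the perturbation may contribute a term of order $j^6I_j^2$. So the KdV twist does not dominate at high modes. In its place we propagate a weak non-degeneracy condition, in the spirit of \cite{Ru,BaBeM}. The normal frequencies have an expansion
\[
\mu_a\sim M_3a^3+M_1a+M_{-1}a^{-1}+M_{-3}a^{-3}+M_{-5}a^{-5}+\cdots
\]
(for finite-gap solutions of KdV such expansions are in \cite{KM}). We require that, as functions of the parameters, these five coefficients span at least three dimensions modulo the tangential frequencies. This rules out all the resonances which obstruct the addition of a high site, without conservation of momentum.

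\smallskip\noindent
{\it Recovering the lost dimension.}
A new tangential frequency may use up one of the three dimensions. The new amplitude gives it back. The reason is that the frequency of an excited mode $j$ differs from the value at $a=j$ of the above expansion by a self-interaction term. This term has an expansion in powers of $j$. We do not control its leading coefficient, but one particular coefficient stays close to its KdV value $-6$, and this suffices (sections \ref{sec:asym}, \ref{sec:add}).

\section{Preliminaries}

\subsection{Hamiltonian formalism}

We write $[\,\cdot\,]_x$ for the average in $x$, and $[\,\cdot\,]$ for the average in all the angular and spatial variables. The symplectic form $\Omega(g,h):=[(\pa_x^{-1}g)h]_x$ is extended bilinearly to complex functions, so that $\Omega(e^{-\ii ax},e^{\ii ax})=\ii/a$. A real linear operator is \emph{Hamiltonian} if it is skew for $\Omega$, and \emph{symplectic} if it preserves $\Omega$. If $S$ is a symmetric set of $2n$ sites, then $H_S$ is the real space spanned by these modes and $S^c:=\Z\setminus(S\cup\{0\})$.

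For $U:\T^n\to C_0^\infty$ and $\om\in\R^n$ put
\[
D:=\om\cdot\pa_\ph,\qquad \mF(U,\om):=DU-\pa_x\nabla H(U),\qquad L:=\pa_U\mF(U,\om).
\]
With $\pa_i:=\pa_{\ph_i}$, differentiation and integration by parts give
\begin{equation}\label{id}
L\pa_iU=\pa_i\mF,\quad [\Omega(\pa_iU,\pa_kU)]=0,\quad [\Omega(\pa_iU,\mF)]=0,\quad [\Omega(Lg,h)]=-[\Omega(g,Lh)].
\end{equation}
These identities hold for any autonomous Hamiltonian.

\subsection{Functional setting}

{\bf Norms.} Let $\la\cdot\ra:=1+|\cdot|$ and $\|g\|_s:=\sum\la\ell,k\ra^s|g_{\ell k}|$ for functions on $\T^n\times\T$. An operator $X(\ph)$ on functions of zero average has matrix entries $X_{ab}(\ph)=\sum_\ell X_{ab}(\ell)e^{\ii\ell\cdot\ph}$, $a,b\ne0$. We set
\[
|X|_s^\pm:=\sum_{\ell,k}\la\ell,k\ra^s\sup_{a-b=k}\la a^3-b^3\ra^{\pm1/2}|X_{ab}(\ell)|,
\]
and let $\mM^\pm$ be the space of operators for which all these norms are finite. The truncation to $|\ell|,|k|\le N$ is denoted by $\Pi_N$.

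The inequality $\la t+t'\ra\le\la t\ra\la t'\ra$ gives
\begin{equation}\label{alg}
|XY|_s^\pm+|YX|_s^\pm\le C_s\big(|X|_s^+|Y|_0^\pm+|X|_0^+|Y|_s^\pm\big).
\end{equation}
The commutators with $\pa_x$ and $\pa_x^3$ map $\mM^+$ into $\mM^-$. Moreover
\begin{equation}\label{cubes}
|a^3-b^3|\ge\max\{\tfrac12(a^2+b^2),\tfrac14|a-b|^3\}\qquad\text{for integers }a\ne b .
\end{equation}
Hence $h\mapsto\pa_x(qh)$ belongs to $\mM^-$ if $q$ is smooth and $[q]_x=0$. The inverse of an invertible symplectic $\Phi\in\mM^+$ is $\pa_x\Phi^T\pa_x^{-1}\in\mM^+$.

We use the standard fact that products, composition of smooth functions and inversion of diffeomorphisms are smooth tame maps \cite{Ha}. That is, near a compact set they satisfy estimates which are linear in the high norms, with a loss of derivatives independent of $s$, and so does each of their differentials.

\smallskip\noindent
{\bf Parameters.} Parameters $\lm$ range in a closed box $\mO$, and $K$ denotes a compact subset of its interior. The \emph{jet} of a function is $Jg(\lm):=(\pa^\beta g(\lm))_{|\beta|\le2}$.

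\begin{lemma}\label{lem:par}
$(i)$ A smooth function which vanishes on a measurable set vanishes to infinite order at the density points of that set.

$(ii)$ If $\sup_K|g_a|=O(a^{-\infty})$ and $\|g_a\|_{C^3}=O(a^3)$ as $a\to\infty$, then $Jg_a(\lm)=O(a^{-\infty})$ at every density point of $K$.

$(iii)$ If $\|g\|_{C^3}\le C_1$, $C_1\ge1$ and $\eta\le1/2$, then $\{|Jg|\ge1,\ |g|\le\eta\}$ has measure at most $CC_1\eta^{1/2}$.
\end{lemma}

\begin{proof}
The coefficients of a polynomial of given degree are bounded by a constant times its supremum on any subset which fills half of the unit ball. Apply this to Taylor polynomials on balls of radius $t\to0$. This gives $(i)$. It also gives $|Jg_a(\lm)|\le C(t^{-2}\sup_K|g_a|+a^3t)$, and $(ii)$ follows by taking for $t$ a large negative power of $a$.

For $(iii)$, divide $\mO$ into boxes of side about $c/C_1$. On each box which meets the set, some directional derivative of order one or two is bounded below. On each line in that direction the set has length $O(\eta^{1/2})$. Now sum over the boxes.
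\end{proof}

\section{The nonlinear functional setting}

\subsection{Change of the space and time variables}

We have $Lh=Dh+\pa_x\big(\pa_x(c_1h_x)+c_0h\big)$, where $c_1=F_{u_xu_x}$ and $c_0=\pa_x(F_{uu_x})-F_{uu}$ are evaluated along $U$. All our tori are small enough to have $c_1>0$. Given real functions $\alpha(\ph)$, $p(\ph)$ with $\sigma:=1+D\alpha>0$, define
\begin{gather*}
\varpi:=[c_1^{-1/3}]_x^{-3},\qquad \psi:=x+\pa_x^{-1}\big((\varpi/c_1)^{1/3}-1\big)+p,\\
\kappa(\ph,x):=(\ph+\om\alpha(\ph),\psi(\ph,x)),\qquad \Psi g:=\psi_x\,(g\circ\kappa).
\end{gather*}
The map $\kappa$ is a diffeomorphism, and its first component has Jacobian $\sigma$. We call the new variables $(\vartheta,y)$. The operator $\Psi$ preserves $\Omega$ at corresponding values of $\ph$ and $\vartheta$. Put
\[
c:=D\psi+(c_1\psi_{xx})_x+c_0\psi_x,\qquad [c\psi_x]_x=:Dp+c^\flat,\qquad q\circ\kappa:=\sigma^{-1}\big(c-[c\psi_x]_x\big).
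\]
Then $c^\flat(\ph)$ depends only on $(U,\om)$, and $[q]_y=0$. Write $\Psi g=\pa_x((\pa_y^{-1}g)\circ\kappa)$ and use $c_1\psi_x^3=\varpi$, which implies $c_1\psi_x\psi_{xx}+(c_1\psi_x^2)_x=0$. The chain rule gives
\begin{equation}\label{conj}
L\Psi g=\sigma\Psi\big(Dg+\pa_y(qg)\big)+\varpi\,\Psi g_{yyy}+(Dp+c^\flat)\Psi g_y .
\end{equation}

\subsection{The unknowns and the equations}\label{sec:data}

Fix a symmetric set $S$ of $2n$ sites. A \emph{datum} is a collection
\[
\X=(U,\om,\alpha,p,m_3,m_1,r,B,\Phi).
\]
Here $U,\om,\alpha,p$ are as above, $m_3>0$, $m_1\in\R$, $r=(r_a)_{a\in S^c}$ is a real odd sequence in $\ell^\infty$, $B$ is a constant Hamiltonian operator on $H_S$, and $\Phi\in\mM^+$ is invertible and symplectic. We set
\begin{gather*}
\mu_a:=m_3a^3+m_1a+r_a\quad(a\in S^c),\qquad\mu_0:=0,\qquad \mN:=B\oplus\operatorname{diag}_{a\in S^c}(\ii\mu_a),\\
L':=D+m_3\pa_y^3-m_1\pa_y+\pa_y(q\,\cdot),\qquad \mW:=\Psi\Phi .
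\end{gather*}
The \emph{errors} of $\X$ are
\[
E_1:=\mF(U,\om),\qquad E_2:=(m_3\sigma-\varpi,\ m_1\sigma+Dp+c^\flat),\qquad E_3:=\Phi^{-1}L'\Phi-(D-\mN).
\]
The operator $E_3$ is Hamiltonian and belongs to $\mM^-$. If $E_2=E_3=0$, then \eqref{conj} becomes
\begin{equation}\label{red}
L\mW=\sigma\mW(D-\mN).
\end{equation}

We call $\X$ \emph{exact} if its errors vanish and $V_i:=\mW^{-1}\pa_iU$, $i\le n$, are constant, linearly independent vectors of $H_S$. In that case \eqref{id} and \eqref{red} show that the $V_i$ span a Lagrangian subspace of $H_S$ contained in $\ker B$. Since $B$ is Hamiltonian, its range lies in that subspace, and $B^2=0$. In the time $t+\alpha(\om t)$, the equation linearized at $U(\om t)$ becomes $\dot g=\mN g$. Its solutions are bounded in every Sobolev norm, apart from a linear drift along the $V_i$. Thus \emph{an exact datum gives a linearly stable quasi-periodic solution}.

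\subsection{The homological equations}

We need to invert the three operators
\begin{equation}\label{hom}
D\ \text{ on scalar functions},\qquad D-\mN,\qquad \mM^+\ni X\mapsto[D-\mN,X]\in\mM^-.
\end{equation}
The \emph{resonant part} of a scalar function is its average. The resonant part $g^\natural$ of a function $g(\vartheta,y)$ is the $\vartheta$-average of its component in $H_S$. The resonant part $X^\natural$ of an operator is the $\vartheta$-average of its $S\times S$ block and of its diagonal entries $X_{aa}$, $a\in S^c$.

On elements with zero resonant part, each operator in \eqref{hom} splits into finite blocks $\ii\Delta-\tilde B$. Here $\tilde B$ is $0$, a multiplication by $\pm B$, or $[B,\cdot\,]$, so that $\tilde B^3=O(|B^2|)$, and $\Delta$ is one of the \emph{divisors}
\[
\Delta_{\ell ab}:=\om\cdot\ell+\mu_a-\mu_b,\qquad \ell\in\Z^n,\quad a,b\in S^c\cup\{0\},\quad(\ell,a-b)\ne(0,0).
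\]
The Melnikov conditions are
\begin{equation}\label{mel}
|\Delta_{\ell ab}|\ge\gamma\la a^3-b^3\ra\la\ell\ra^{-\tau}\quad\text{for all divisors},\qquad\tau:=2n+4 .
\end{equation}
If they hold and $B^2=0$, the blocks are inverted by finite Neumann series. Then the operators \eqref{hom} are invertible off the resonant parts, with a finite loss of derivatives. The inverses preserve reality and the Hamiltonian property, by uniqueness.

\begin{lemma}\label{lem:inv}
Assume $E_2=E_3=0$ and \eqref{mel}. Let $Z_1,\dots,Z_n\in\ker L$ be such that $V_i=\mW^{-1}Z_i$ is a constant basis of a Lagrangian subspace of $H_S$. If $[\Omega(Z_i,R)]=0$ for all $i$, then $Lh+\zeta\cdot Z=R$ has the solution $(h,\zeta)$ defined by
\begin{equation}\label{sol}
\tilde R:=\mW^{-1}(R/\sigma),\qquad\zeta\cdot V=\tilde R^\natural,\qquad h:=\mW(D-\mN)^{-1}(\tilde R-\tilde R^\natural)+\alpha\,\zeta\cdot Z .
\end{equation}
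\end{lemma}

\begin{proof}
As above, $B^2=0$. Since $d\vartheta=\sigma d\ph$, we have $\Omega(V_i,\tilde R^\natural)=[\Omega(V_i,\tilde R)]=[\Omega(Z_i,R)]=0$. Hence $\tilde R^\natural$ lies in the span of the $V_i$. Now use \eqref{red} and $L(\alpha Z_i)=(\sigma-1)Z_i$.
\end{proof}

\subsection{Formal solutions}

\begin{definition}\label{def:formal}
A smooth family of data $\X(\lm,\e)$, $\lm\in\mO$, $|\e|\le\e_0$, is a \emph{formal solution on $K$} if:
\begin{itemize}
\item[(a)] $E_1,E_2,E_3$ and $B^2$ vanish to infinite order on $K\times\{0\}$;
\item[(b)] for suitable $k_i\in\{0,1\}$ the functions $Z_i=\e^{-k_i}\pa_iU$ are smooth, and on $K\times\{0\}$ the $\mW^{-1}Z_i$ are constant, linearly independent vectors of $H_S$.
\end{itemize}
\end{definition}

To construct formal solutions we compute with power series in $\e$ whose coefficients are smooth in $\lm$, modulo coefficients which are flat on $K$. If a divisor satisfies $|\Delta|\ge\eta$ on $K$, we replace $1/\Delta$ by $\chi(\Delta/\eta)/\Delta$. Here $\chi$ is even and smooth, vanishes near $0$, and equals $1$ outside $(-1/2,1/2)$. When $\eta$ is the right hand side of \eqref{mel}, each derivative in $\lm$ costs only a power of $\la\ell\ra$, so the inverses act on our series. Borel's lemma then turns the series into a smooth family. For $\Phi$ we apply it to the Hamiltonian series $\log(\Phi|_{\e=0}^{-1}\Phi)$.

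\begin{lemma}\label{lem:formal}
Let $k_0\ge0$. Consider a power series of data with $E_1=E_2=0$ and $E_3=O(\e^{k_0+1})$, which satisfies $(b)$. Assume that, off the resonant parts, the operators \eqref{hom} have inverses of the form $\e^{-k_0}\times$(power series). Then a formal solution is obtained by changing $\Phi$ by $O(\e)$ and $(r,B)$ by $O(\e^{k_0+1})$.
\end{lemma}

\begin{proof}
Suppose $E_3=O(\e^k)$ with $k>k_0$. Solve $[D-\mN,X]=E_3^\natural-E_3$ with $X=O(\e^{k-k_0})$ Hamiltonian, and replace $(\Phi,\mN)$ by $(\Phi e^X,\mN-E_3^\natural)$. The $r_a$ remain real and odd, because $E_3$ is Hamiltonian. By \eqref{alg} the new error is $O(\e^{2k-k_0})=O(\e^{k+1})$. The assumption on the inverses persists, by Neumann series. Iterating, we get $E_3=0$.

Now $(D-\mN)\mW^{-1}Z_i=0$. Hence the $\mW^{-1}Z_i$ equal their resonant parts and lie in $\ker B$. They are independent by $(b)$ and isotropic by \eqref{id}. Therefore $B^2=0$.
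\end{proof}

\section{The Nash--Moser iteration}\label{sec:NM}

\begin{theorem}\label{thm:NM}
Let $\X$ be a formal solution on $K$. For small $\delta>0$ there is a smooth family of data $\X^\delta$ on $\mO\times[0,3\delta]$ such that:
\begin{itemize}
\item[(i)] $\X^\delta-\X=O(\delta^\infty)$ in all norms, with all its derivatives in $(\lm,\e)$;
\item[(ii)] $\X^\delta$ is exact at every point of $K\times[\delta,2\delta]$ at which it satisfies \eqref{mel} with $\gamma=\delta^3$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\|\X\|_s$ be $1$ plus the sum of the norms of the components of $\X$, and let $e:=\|E_1\|_0+\|E_2\|_0+|E_3|_0^-$. Fix a large $s_1$ and a small $\|\ \|_{s_1}$-neighbourhood of the given compact family. In it the errors, the $V_i$ and the operators $\mW^{\pm1}$ satisfy uniform tame estimates. Put $N_k:=\delta^{-(3/2)^k}$ and $\tau_1:=\tau+4$. Exponents denoted by $C$ do not depend on $s,k,\delta$.

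At the scale $N=N_k$, call $Y$ \emph{moderate} if $\|Y\|_s\le C_sN^C$ for all $s$. Then $Y-\Pi_NY=O(N^{-\infty})$ in every norm. We write $Y=O_*(\eta)$ if $Y$ is moderate and $\|Y\|_0\le N^C\eta+O(N^{-\infty})$. A fixed loss of derivatives only changes the exponent $C$ in this bound.

\smallskip\noindent
{\sc Step 1:} \emph{One correction.}
Consider a moderate datum in the above neighbourhood. Assume that $|\zeta\cdot V^\natural|\ge N^{-2}|\zeta|$ for $\zeta\in\R^n$, that $e+|B^2|\le N^{-C_0}$ with $C_0$ large and fixed, and that
\begin{equation}\label{melN}
|\Delta_{\ell ab}|\ge N^{-\tau_1}\la a^3-b^3\ra\qquad\text{for all divisors with }|\ell|\le N .
\end{equation}
Then the blocks of \eqref{hom} with $|\ell|\le N$ are invertible, with a loss $N^C$. This remains true after changes of size $O_*(e)$ in $\om,m_3,m_1$. We make three successive corrections.

\emph{The torus.} By \eqref{conj}, identity \eqref{red} holds up to an operator which sends $O_*(\eta)$ to $O_*(e\eta)$. Thus \eqref{id} gives $(D-\mN)V_i=O_*(e)$, and then
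\begin{equation}\label{appr}
V_i-V_i^\natural,\quad BV_i^\natural,\quad\Omega(V_i^\natural,V_{i'}^\natural)\ =\ O_*(e).
\end{equation}
So the span $\mathcal V$ of the $V_i^\natural$ is Lagrangian up to $O_*(e)$. Consequently
\begin{equation}\label{lagr}
\operatorname{dist}(g,\mathcal V)\le N^C\max_i|\Omega(V_i^\natural,g)|+O_*(e)|g|,\qquad g\in H_S .
\end{equation}
Taking $g=Bg'$ and using that $B$ is Hamiltonian, we find $B^2=O_*(e)$.

Let $R=-E_1$, $Z_i=\pa_iU$, and let $\tilde R$ be as in \eqref{sol}. By \eqref{id} we have $[\Omega(V_i,\tilde R)]=0$. Hence $\operatorname{dist}(\tilde R^\natural,\mathcal V)=O_*(e^2)$, by \eqref{appr} and \eqref{lagr}. Let $\zeta\cdot V^\natural$ be the orthogonal projection of $\tilde R^\natural$ on $\mathcal V$, and let
\[
h:=\Pi_N\big(\mW(D-\mN)^{-1}\Pi_N(\tilde R-\tilde R^\natural)+\alpha\,\zeta\cdot Z\big).
\]
The proof of Lemma \ref{lem:inv} gives $h,\zeta=O_*(e)$ and $Lh+\zeta\cdot Z=-E_1+O_*(e^2)$. Replace $(U,\om)$ by $(U+h,\om+\zeta)$. Now $E_1=O_*(e^2)$, and the other errors are $O_*(e)$.

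\emph{The change of variables.} Replace $m_3$ by $[\varpi]$ and $m_1$ by $-[c^\flat]$. Next replace $\alpha$ by $\alpha-D^{-1}\Pi_N(\sigma-\varpi/m_3)$. Then, with the new $\sigma$, replace $p$ by $p-D^{-1}\Pi_N(m_1\sigma+Dp+c^\flat)$. These changes are $O_*(e)$. They do not affect $E_1$, they make $E_2=O(N^{-\infty})$, and they leave $E_3=O_*(e)$.

\emph{The conjugacy.} Solve $[D-\mN,X]=E_3^\natural-\Pi_NE_3$, and replace $(\Phi,\mN)$ by $(\Phi e^X,\mN-E_3^\natural)$. This does not affect $E_1,E_2$. By the Lie series and \eqref{alg}, it makes $E_3=O_*(e^2)$.

We have obtained a datum $\X^+$ with
\begin{equation}\label{step}
\X^+-\X=O_*(e),\quad e^+=O_*(e^2),\quad(B^+)^2=O_*(e),\quad\|\X^+\|_s\le C_sN^C\|\X\|_s\quad(s\ge s_1).
\end{equation}
The last bound holds because $h$, $X$ and the corrections of $\alpha,p$ are truncated tame expressions, so their fixed loss of derivatives costs a factor $N^C$.

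\smallskip\noindent
{\sc Step 2:} \emph{Iteration.}
Let $\X_0:=\X$, and let $O_0$ be the $\delta/2$-neighbourhood of $K\times[\delta,2\delta]$. On $O_0$ we have $e_0+|B^2|=O(\delta^\infty)$ and $|\zeta\cdot V^\natural|\ge c\delta|\zeta|$, by Definition \ref{def:formal}.

Given $\X_k$ and $O_k$, let $G_k\subset O_k$ be the set where \eqref{melN} holds, and let $t_k:=N_k^{-\tau_1-2}$. Choose a cutoff $0\le\chi_k\le1$ supported in the interior of $G_k$, with $|\pa^\beta\chi_k|\le C_\beta t_k^{-|\beta|}$, and equal to $1$ at the centres of the balls of radius $t_k$ contained in $G_k$. Define $\X_{k+1}$ by multiplying the corrections of Step 1 by $\chi_k$; the new conjugacy is $\Phi e^{\chi_kX}$. Let $O_{k+1}:=\{\chi_k=1\}$, and let $e_k$ be the supremum of the error on $O_k$.

The last bound in \eqref{step} gives $\|\X_k\|_s\le C_s^{k+1}N_k^{2C}\le C_s'N_k^{2C+1}$, so $\X_k$ is moderate. Moreover
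\begin{equation}\label{quad}
e_{k+1}\le N_k^Ce_k^2+O(N_k^{-\infty}).
\end{equation}
For a fixed large $M$ and small $\delta$, induction gives $e_k\le N_k^{-M}$. By \eqref{step} this also reproduces the hypotheses of Step 1 on each $G_k$. If $e_k=O(N_k^{-M'})$ uniformly in $k$ and $\delta$, with $M'\ge M$, then \eqref{quad} and $e_0=O(\delta^\infty)$ give the same bound with the exponent $\frac23(2M'-C)\ge M'+1$. Hence $e_k=O(N_k^{-\infty})$, and $\X_{k+1}-\X_k=O(N_k^{-\infty})$ in every norm, on the whole box.

\smallskip\noindent
{\sc Step 3:} \emph{Derivatives in the parameters.}
We claim that, for each $\beta$ and $s$, $\|\pa^\beta\X_k\|_s$ is bounded by a fixed power of $N_k$. The corrections of Step 1 are built from smooth tame maps, truncations, the inverses of the blocks and the projection on $\mathcal V$. Therefore all their differentials with respect to the datum are bounded by powers of $N_k$. Thanks to the truncations, the first differential is bounded from $\|\ \|_s$ to $\|\ \|_s$, $s\ge s_1$. The chain rule and induction on $|\beta|$ give
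\[
\|\pa^\beta\X_{k+1}\|_s\le N_k^{C(\beta,s)}\big(1+\|\pa^\beta\X_k\|_s\big).
\]
Since $N_0\cdots N_{k-1}\le N_k^2$, the claim follows. Interpolating in the parameters with the result of Step 2, we get $\pa^\beta(\X_{k+1}-\X_k)=O(N_k^{-\infty})$. So $\X^\delta:=\lim\X_k$ is smooth and satisfies $(i)$.

\smallskip\noindent
{\sc Step 4:} \emph{Proof of $(ii)$.}
Take a point as in $(ii)$. There the divisors of $\X^\delta$ with $|\ell|\le N_k$ have modulus at least $2N_k^{-\tau_1}\la a^3-b^3\ra$. On the ball of radius $2t_k$ about the point, the divisors of $\X_k$ differ from these values by $O(N_kt_k)\la a^3-b^3\ra$. By induction this ball lies in $G_k$, because $2t_{k+1}\le t_k$. So the point belongs to every $O_k$. Passing to the limit in the errors and in \eqref{appr}, we see that $\X^\delta$ is exact there.
\end{proof}

\section{Bifurcation from the origin}\label{sec:origin}

In this section $n=\nu$, $\lm=\xi$, and $\mO\subset(0,1)^\nu$. Put
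\[
v:=\sum_i2\sqrt{\xi_i}\cos(\ph_i+j_ix),\qquad\bar\om:=(j_i^3),\qquad\om':=(-6\xi_i/j_i),\qquad\om^*:=\bar\om+\e^2\om'.
\]
Let $K$ be a compact set on which $|\om'\cdot\ell|\ge\gamma_0\la\ell\ra^{-\tau}$ for $\ell\ne0$, with $\gamma_0>0$ fixed. Let $\mR(\ph)$ be the rotation which multiplies the modes $\pm j_i$ by $e^{\pm\ii\ph_i}$ and fixes the others.

\subsection{Birkhoff normal form}

We use the quartic normal form of KdV, at the formal level only (\cite{KaP}; it is also the computation of \cite[section 3]{BBM} with all sites tangential). There are a cubic and a quartic Hamiltonian, supported on the monomials $\prod z_{a_i}$ with $\sum a_i=0\ne\sum a_i^3$ and with coefficients $O(|\sum a_i^3|^{-1})$, such that the composition $\Phi_B$ of their formal time-one flows satisfies
\begin{equation}\label{BNF}
H\circ\Phi_B=H_*+O(z^5),\qquad H_*:=\sum_{a>0}\big(a^2|z_a|^2-3a^{-2}|z_a|^4\big).
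\end{equation}
The map $\Phi_B$ commutes with translations in $x$.

The differentials at a smooth $z(\ph)$ of the two generating vector fields lie in $\mM^+$. Indeed their diagonal entries vanish. For the quartic one, the coefficient of $z_{a_1}z_{a_2}$ in the entry $(a,b)$ is $O(|a|\la a_1^3+a_2^3\ra/\la a^3-b^3\ra)$, and \eqref{cubes} applies. The cubic one is bounded in the same way. By \eqref{alg}, if $z=O(\e)$ is a power series, then $d\Phi_B(z)$ is a symplectic power series in $\mM^+$.

The equations of $H_*$ are $\dot z_a=\ii(a^3-6|z_a|^2/a)z_a$. They have the torus $\e v$, with frequency $\om^*$. After conjugation by $\mR$, the linearized operator at this torus is
\begin{equation}\label{model}
\om^*\cdot\pa_\ph-\mN^*,\qquad\mN^*:=\e^2B'\oplus\operatorname{diag}(\ii a^3),\qquad(B'g)_{j_i}:=\ii\om_i'(g_{j_i}+g_{-j_i}),
\end{equation}
and $(B')^2=0$. Its divisors are $(\bar\om\cdot\ell+a^3-b^3)+\e^2\om'\cdot\ell$. If the integer in parentheses is not zero, its modulus is at least $c\la a^3-b^3\ra/\la\ell\ra$. If it is zero, then $\ell\ne0$ and $\la a^3-b^3\ra\le C\la\ell\ra$. Hence the operators \eqref{hom} have inverses of the form $\e^{-2}\times$(power series). The same is true after any change of order $\e^3$ in $\om,m_3,m_1,r,B$.

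\subsection{The formal solution}

\begin{proposition}\label{prop:origin}
There is a formal solution on $K$ with
\begin{equation}\label{sizes}
U=\e v+O(\e^2),\qquad\alpha,\ p,\ \Phi-\mR=O(\e),\qquad\om-\om^*,\ m_3-1,\ m_1,\ r=O(\e^3).
\end{equation}
Moreover $q=\e q_1+\e^2q_2+\cdots$, where $q_1=-6v$ and $(\bar\om\cdot\pa_\vartheta+\pa_y^3)q_2=-q_1\pa_yq_1$.
\end{proposition}

\begin{proof}
We first solve the invariance equation for $H\circ\Phi_B$, starting from $(z,\om)=(\e v,\om^*)$, whose error is $O(\e^4)$. Suppose that $z=\e v+O(\e^2)$ and $\om=\om^*+O(\e^3)$ have error $\e^kR+O(\e^{k+1})$, with $k\ge4$. By \eqref{id}, $[\Omega(\pa_iv,R)]=0$. The constant vectors $\mR^{-1}\pa_iv$ span a Lagrangian subspace of $H_S$, which therefore contains $(\mR^{-1}R)^\natural$. We remove this part of the error by a change $O(\e^{k-1})$ of $\om$. We remove the rest by a change $O(\e^{k-2})$ of $z$, inverting \eqref{model}. The true linearized operator differs from the model by $O(\e^3)$, and the second differential of the vector field is $O(\e)$. So the new error is $O(\e^{k+1})+O(\e^{2k-3})=O(\e^{k+1})$. By induction we obtain $(z,\om)$, and $U:=\Phi_B(z)$ has $E_1=0$.

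By \eqref{hyp}, $c_1=1+O(\e^3)$ and $c_0=-6U+O(\e^3)$. Since $[U]_x=0$, both $\varpi-1$ and $c^\flat$ are $O(\e^3)$. We obtain $E_2=0$ by setting
\[
m_3=[\varpi],\qquad m_1=-[c^\flat],\qquad\alpha=D^{-1}(\varpi/m_3-1),\qquad p=-D^{-1}(m_1\sigma+c^\flat).
\]
Then $\alpha,p=O(\e)$, while $D\alpha,Dp=O(\e^3)$.

Define $\tilde z$ by $\tilde z(\ph+\om\alpha,x+p)=z(\ph,x)$. Then $\tilde z=\e v+O(\e^2)$ and $D\tilde z=\pa_y\nabla H_*(\tilde z)+O(\e^4)$. By translation invariance, $q=-6\Phi_B(\tilde z)+O(\e^3)$. This proves the assertion on $q$. It also shows that, modulo $\e^3$, $L'$ is the linearized KdV operator at $\Phi_B(\tilde z)$. Differentiating the conjugacy of vector fields expressed by \eqref{BNF}, we get
\[
L'\,d\Phi_B(\tilde z)=d\Phi_B(\tilde z)\big(D-\pa_y\,d\nabla H_*(\e v)\big)+O(\e^3).
\]
Hence $E_3=O(\e^3)$ for $\Phi=d\Phi_B(\tilde z)\mR$, $B=\e^2B'$, $r=0$. Lemma \ref{lem:formal}, with $k_0=2$ and $Z_i=\e^{-1}\pa_iU$, completes the proof.
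\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm1}.}
Apply Theorem \ref{thm:NM} and set $\e=\delta$. The bounds \eqref{sizes} hold for the resulting family, with all derivatives in $\xi$. With $\gamma=\e^3$, condition \eqref{mel} can fail only if $\ell\ne0$ and $|a^3-b^3|\le C|\ell|$. By \eqref{cubes}, for each $\ell$ this leaves $O(|\ell|)$ distinct divisors. The gradient in $\xi$ of each of them is $-6\e^2(\ell_i/j_i)_i+O(\e^3|\ell|)$, so it excludes a set of measure $O(\e\la\ell\ra^{-\tau})$. Thus the family is exact and satisfies \eqref{mel} on a compact set $K_\e\subset K$ with $|K\setminus K_\e|=O(\e)$. Removing a null set, we may assume that every nonempty relatively open subset of $K_\e$ has positive measure.

Label each torus by the vector $\xi'$ for which $\om_i=j_i^3-6\xi'_i/j_i$. The map $\xi\mapsto\e^{-2}\xi'$ is $O(\e)$-close to the identity in $C^1$, and \eqref{form} holds for $\xi'$ with a remainder $O(\e^2)$. Finally let $\e=2^{-k}\to0$, and let $\mO$, $\gamma_0$, $K$ vary with $k$ so that $|K|\to1$. If they vary slowly enough, the labels fill a proportion $1-o(1)$ of $[0,\e^2]^\nu$ and the remainders are $o(\sqrt{|\xi'|})$ in every norm. The union $\mathcal C$ of these sets of labels has the required properties. \qed

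\section{Asymptotics of the normal frequencies}\label{sec:asym}

\subsection{The formal Floquet exponent}

Consider an operator $D+\varpi(\ph)\pa_y^3+\pa_y(\tilde c(\ph,y)\,\cdot)$ with $\varpi>0$, and let $a$ be a real indeterminate. There are unique formal series in decreasing powers of $a$, namely $A(\ph,y;a)=1+O(a^{-1})$ with $[A]_y=1$ and $\Lambda(\ph;a)$, such that the operator sends $g=e^{\ii ay}A$ to $-\ii\Lambda g$. Indeed this equation is equivalent to
\begin{equation}\label{wkb}
\Lambda=\varpi a^3-a[\tilde cA]_y,\qquad
3\varpi a^2A_y=DA+3\ii\varpi aA_{yy}+\varpi A_{yyy}+\ii a(\tilde c-[\tilde cA]_y)A+(\tilde cA)_y .
\end{equation}
The last right hand side has zero $y$-average, so the coefficients are determined recursively. No small divisor occurs.

Given any pair $(U,\om)$, apply this to $\Psi^{-1}L\Psi$ with $\alpha=p=0$, and define
\[
M(a):=[\Lambda]=\sum_{k\le3}M_k(U,\om)\,a^k .
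\]
The $M_k$ are smooth functionals of $(U,\om)$. On formal expressions $e^{\ii ay}(\cdots)$ we interpret $\pa_y^{-1}$ as $(\ii a+\pa_y)^{-1}$. Then $D\log\Omega(\bar g,g)=\ii(\bar\Lambda-\Lambda)$, so $M$ is real. By uniqueness $\bar\Lambda(a)=-\Lambda(-a)$. Hence \emph{$M_k=0$ for even $k$}.

From now on $A(a)$ and $\Lambda(a)$ denote the series associated with the operator $L'$ of a datum. The coefficient of $a^{-1}$ in $A$ is a multiple of $\pa_y^{-1}q$, so $\Lambda=m_3a^3+m_1a+O(a^{-1})$. Suppose $E_2=0$. By \eqref{conj} and uniqueness, the exponent for $\alpha=p=0$ is $\sigma\,\Lambda\circ\kappa+aDp$, whose average is $[\Lambda]$. So $M$ can be computed from $L'$, and $M_3=m_3$. We also put
\[
\mathsf n(a):=\frac{\ii/a}{\Omega(e^{-\ii ay}\bar A,\,e^{\ii ay}A)}=1+O(a^{-1}).
\]

If $\om$ is diophantine, let $\rho(\vartheta;a)$ be $\exp(\ii D^{-1}(\Lambda-M))$ times a real constant series. Then $\hat g_a:=\rho\,e^{\ii ay}A$ solves $(L'+\ii M)\hat g_a=0$, and $\Omega(\bar{\hat g}_a,\hat g_a)$ is independent of $\vartheta$. We choose the constant so that it equals $\ii/a$, that is, $|\rho|^2=\mathsf n$.

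\begin{lemma}\label{lem:asym}
Let a smooth family be exact on $K$ and satisfy there \eqref{mel} and
\begin{equation}\label{diag}
\inf_{a\in S^c}|(\Phi^{-1})_{aa}(\ell=0)|>0 .
\end{equation}
As $a\to+\infty$, $\mu_a$ has the asymptotic expansion $M(a)$. Up to a constant of modulus one, $\Phi e^{\ii ay}$ has the asymptotic expansion $\hat g_a$, in every norm. At density points of $K$, $J\mu_a\sim\sum_ka^kJM_k$.
\end{lemma}

\begin{proof}
Take Borel sums of $M(a)$ and $\hat g_a$, and subtract from the latter its $y$-average, which is $O(a^{-\infty})$. Then $g:=\Phi^{-1}\hat g_a$ satisfies $(D-\mN+\ii M(a))g=O(a^{-\infty})$ in every norm. Since $\|\hat g_a-e^{\ii ay}\|_0=O(a^{-1})$, the Fourier coefficient $g_{0a}$ is bounded away from zero, by \eqref{diag}. So $\mu_a-M(a)=O(a^{-\infty})$, uniformly on $K$. Now \eqref{mel} gives $g=g_{0a}e^{\ii ay}+O(a^{-\infty})$. As $\Phi$ is symplectic, $|g_{0a}|=1+O(a^{-\infty})$. The last assertion follows from Lemma \ref{lem:par}-$(ii)$.
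\end{proof}

\subsection{Interaction of two high modes}

Write $\nabla H(U+h)=\nabla H(U)+d\nabla H(U)h+T_2(h,h)+T_3(h,h,h)+\cdots$, with $T_k$ symmetric multilinear differential operators. The forms $[T_k(h_1,\dots,h_k)h_{k+1}]$ are symmetric too. In the variables $(\vartheta,y)$ these operators become $\tilde T_k$, where
\[
\tilde T_k(g_1,\dots,g_k)\circ\kappa:=\sigma^{-1}T_k(\Psi g_1,\dots,\Psi g_k).
\]
Thus $\pa_xT_k(\Psi g_1,\dots)=\sigma\Psi\pa_y\tilde T_k(g_1,\dots)$, and the averaged forms are unchanged.

Let $a,j$ be real indeterminates and $d:=a+j$. Let $\mathcal P_k$ be the space of polynomials in $d$ of degree at most $k$ whose coefficients are power series in $1/a,1/j$ over $C^\infty(\T^{n+1})$. The operator $\tilde T_2$ has the form $R_0+\pa_yR_1$, where $R_0,R_1$ contain at most one derivative of each argument. Therefore
\[
\mathsf v(a,j):=e^{-\ii dy}\,\tilde T_2\big(e^{\ii ay}A(a),e^{\ii jy}A(j)\big)\in aj\,\mathcal P_1 .
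\]
Since $a^3+j^3-d^3=-3ajd$, we have
\[
e^{-\ii dy}\big(L'+\ii\Lambda(a)+\ii\Lambda(j)\big)e^{\ii dy}=-3\ii m_3ajd+Y,\qquad Y:\mathcal P_k\to\mathcal P_{k+2}.
\]
We invert this operator by Neumann series, and define
\begin{align}
\mathsf z(a,j)&:=\sum_{m\ge0}(-3\ii m_3ajd)^{-m-1}(-Y)^m(\ii d+\pa_y)\mathsf v,\qquad
G(a,j):=[\mathsf n(a)\mathsf n(j)\,\bar{\mathsf v}\,\mathsf z],\label{neu}\\
Q(a,j)&:=\big[\mathsf n(a)\mathsf n(j)\,\tilde T_3\big(e^{\ii jy}A(j),e^{-\ii jy}\bar A(j),e^{\ii ay}A(a)\big)\,e^{-\ii ay}\bar A(a)\big],\notag\\
P(a,j)&:=a\big(4G(a,j)+4G(a,-j)+6Q(a,j)\big),\qquad\mathsf s(j):=j\big(2G(j,j)+3Q(j,j)\big).\notag
\end{align}
These are formal sums of homogeneous rational functions of decreasing degrees, with finitely many terms in each degree. Expanding $(a\pm j)^{-1}$ in powers of $j/a$, we write $P=\sum_ka^kP_k(j)$. Here $k$ is bounded above, and each $P_k$ is a series in decreasing powers of $j$. We set
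\begin{equation}\label{twist}
\mathfrak s(\X):=\text{the coefficient of $j^{-1}$ in }\ \mathsf s(j)-\sum_{k\ge-5}j^kP_k(j).
\end{equation}

\begin{lemma}\label{lem:P}
$(i)$ The number $\mathfrak s(\X)$ depends continuously on $\X$ in the $C^\infty$ topology. It equals $-6$ when $U=0$, $\alpha=p=0$, $m_3=1$, $m_1=0$.

$(ii)$ For $k\ge-5$, $P_k(j)$ has degree at most $5$.
\end{lemma}

\begin{proof}
$(i)$ Only the components of degree $-2$ of $G$ and $Q$ contribute to \eqref{twist}. They are computed by finitely many operations, none of which is $D^{-1}$. For the trivial datum, $A=\mathsf n=1$, $\mathsf v=3$ and $Q=0$. So $G=-3/(aj)$, $P=0$ and $\mathsf s=-6/j$.

$(ii)$ The term $aQ$ has degree at most $2$ in $j$. The $m$-th term of $aG$ is a sum of multiples of
\[
a^{2-m-k'}j^{1-m-k''}d^{\,l},\qquad k',k''\ge0,\quad-m-1\le l\le m+2 .
\]
If $l\ge0$, such a term has degree at most $3$ in $j$. If $l<0$ and $m\ge1$, its total degree is at most $0$, so its coefficient of $a^k$ has degree at most $-k\le5$ in $j$.

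It remains to consider the polar part for $m=0$, which is a multiple of $[\mathsf n(a)\mathsf n(j)\bar{\mathsf v}\mathsf v_y]/(jd)$. The series $\mathsf v(a,-a)$ is real and $\mathsf n$ is independent of $y$, so the numerator vanishes at $j=-a$. Its homogeneous components are Laurent polynomials of degree at most $4$ in $j$, and they are therefore divisible by $d$. So this part has degree at most $2$ in $j$. The same bounds hold for $G(a,-j)$.
\end{proof}

\subsection{Admissible families}

\begin{definition}
A smooth family of data with $n$ angles is \emph{admissible on $K$} if $|K|>0$ and, at every point of $K$, it is exact, satisfies \eqref{mel} with a common $\gamma>0$, and has the following properties:
\begin{itemize}
\item[(A1)] $J\om_1,\dots,J\om_n,Jm_3$ are linearly independent;
\item[(A2)] $J\om_1,\dots,J\om_n,JM_3,JM_1,JM_{-1},JM_{-3},JM_{-5}$ span a space of dimension at least $n+3$;
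\item[(A3)] $\mathfrak s(\X)\ne0$, and \eqref{diag} holds;
\item[(A4)] $U:\T^n\to C^\infty_0$ is an embedding.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:start}
If $\nu\ge2$, $|K|>0$ and $\e$ is small, the family constructed in the proof of Theorem \ref{thm1} is admissible on $K_\e$.
\end{proposition}

\begin{proof}
Conditions (A1), (A3), (A4) follow from \eqref{sizes} and Lemma \ref{lem:P}-$(i)$. For (A2) we compute $M(a)$ modulo $\e^5$ along the formal solution. Write $\Lambda=m_3a^3+m_1a+\varrho$. In Fourier variables, \eqref{wkb} reads $\varrho=-a[qA]_y$ and
\[
d_{\ell k}A_{\ell k}=(qA)_{\ell k}+\frac{(\varrho A)_{\ell k}}{a+k}\quad(k\ne0),\qquad
d_{\ell k}:=3m_3ak+\frac{m_3k^3+m_1k-\om\cdot\ell}{a+k}.
\]
Let $\mathcal G$ be the multiplier which equals $1/d_{\ell k}$ for $k\ne0$ and $0$ for $k=0$. Call $(\ell,k)$, $k\neq 0$, an \emph{Airy mode} if $\bar\om\cdot\ell=k^3$. For such modes
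\begin{equation}\label{cancel}
d_{\ell k}^{-1}+d_{-\ell,-k}^{-1}=O(\e^2).
\end{equation}
Since $q_1=-6v$, this gives $\varrho=O(\e^3)$, and then
\[
[\varrho]=-a\big[q(\mathcal Gq+\mathcal Gq\mathcal Gq+\mathcal Gq\mathcal Gq\mathcal Gq)\big]+O(\e^5).
\]
Three Airy modes cannot have sum zero, because $k_1+k_2+k_3=0$ implies $\sum k_i^3=3k_1k_2k_3$. Together with \eqref{cancel}, this shows that $[\varrho]=O(\e^4)$, and that the coefficient of $\e^4$ involves only $q_1$, $\om'$ and the non-Airy modes of $q_2$. The latter are determined by Proposition \ref{prop:origin}. After averaging, this coefficient is a quadratic form in $\xi$. Its term in $\xi_i^2$ is the same as for the single site $j_i$.

Take first the single site $j=1$, and put $\beta=-6\e\sqrt\xi$. The relevant part of $q$ is $2\beta\cos(\vartheta+y)+\frac13\beta^2\cos2(\vartheta+y)$, and $\om^*=1-\beta^2/6$. To the required order, $d_k:=d_{kk}$ is
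\[
d_{\pm1}=\pm3a\pm\frac{\beta^2}{6(a\pm1)},\qquad d_{\pm2}=\pm\frac{6(a\pm1)^2}{a\pm2}.
\]
Hence, modulo $\e^5$,
\begin{align*}
-\frac{[\varrho]}a&=\beta^2\Big(\frac1{d_1}+\frac1{d_{-1}}\Big)+\beta^4\sum_\pm\frac1{d_{\pm2}}\Big(\frac16+\frac1{d_{\pm1}}\Big)^2+\frac{\beta^4}{3d_1d_{-1}}\\
&=\frac{\beta^4}{216a^2}\Big(\frac8{a^2-1}+\frac{(a+2)^3}{(a+1)^2}-\frac{(a-2)^3}{(a-1)^2}-8\Big)=\frac{\beta^4}{54(a^2-1)^2}.
\end{align*}
A general site $j$ reduces to this case by the scaling $(a,\xi,\varrho)\mapsto(a/j,\xi/j^4,\varrho/j^3)$. So the coefficient of $\e^4\xi_i^2$ in $[\varrho]$ is $-24j_i^{-2}a(a^2-j_i^2)^{-2}$. Therefore
\[
M_{-3}=\e^4\Big(-24\sum_ij_i^{-2}\xi_i^2+\cdots\Big)+O(\e^5),\qquad
M_{-5}=\e^4\Big(-48\sum_i\xi_i^2+\cdots\Big)+O(\e^5),
\]
where the dots stand for mixed terms $\xi_i\xi_k$, $i\ne k$. These formulas hold for the jets at the points of $K$. For $\nu\ge2$ the two quadratic forms are linearly independent. By \eqref{sizes}, the jets of $m_3$, $\e^{-2}(\om_i-j_i^3m_3)$, $\e^{-4}M_{-3}$, $\e^{-4}M_{-5}$ converge as $\e\to0$ to the jets of $1$, of $-6\xi_i/j_i$ and of these two forms. The limits are $\nu+3$ independent vectors. Since $JM_3-Jm_3=O(\e^\infty)$ on $K$, (A2) follows.
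\end{proof}

\section{Adding a tangential site}\label{sec:add}

This section proves the inductive step.

\begin{proposition}\label{prop:add}
Let $\X$ be admissible on $K$, with sites $S$. For every sufficiently large $j$, and then every sufficiently small $\delta$, there is a family $\X^\delta$ with sites $S\cup\{\pm j\}$ which is admissible on a compact set $K^\delta\subset K\times[\delta,2\delta]$. It satisfies, in all norms,
\[
U^\delta(\lm,\e)=U(\lm)+O(\delta),\qquad\om^\delta(\lm,\e)=(\om(\lm),\mu_j(\lm))+O(\delta),\qquad m_3^\delta(\lm,\e)=m_3(\lm)+O(\delta).
\]
\end{proposition}

Let $\theta$ be the new angle. We regard $\X$ as a datum $\X^j$ with $n+1$ angles and sites $S\cup\{\pm j\}$, as follows. The frequency vector is $(\om,\mu_j)$ and the tangential block is $B\oplus0$. The conjugacy is $\Phi$, composed on the right with the rotation of the modes $\pm j$ by the new angle. The other components are unchanged. The errors of $\X^j$ vanish on $K$, and (A3) still holds. The divisors of $\X^j$ are
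\begin{equation}\label{newdiv}
\om\cdot\ell+k\mu_j+\mu_a-\mu_b,\qquad k\in\Z,\quad a,b\in(S^c\cup\{0\})\setminus\{\pm j\}.
\end{equation}

\subsection{Non-resonance conditions}

\begin{lemma}\label{lem:meas}
Let a smooth family satisfy {\rm(A1)} on a compact set $K'$ on which none of its divisors vanishes. For small $\gamma$, the subset of $K'$ where \eqref{mel} fails has measure $O(\gamma^{1/2})$. This holds uniformly for all families which are close enough to the given one in $C^3(\mO)$.
\end{lemma}

\begin{proof}
We have $\Delta_{\ell ab}=\om\cdot\ell+(a^3-b^3)m_3+O(\la a-b\ra)$ in $C^3$. By (A1) and \eqref{cubes}, all but finitely many divisors satisfy $|J\Delta_{\ell ab}|\ge c(|\ell|+|a^3-b^3|)$ on $K'$. The finitely many exceptions are bounded away from zero on $K'$. For the others, \eqref{mel} can fail only if $|a^3-b^3|\le C|\ell|$, which leaves $O(|\ell|)$ divisors for each $\ell$. By Lemma \ref{lem:par}-$(iii)$ each of them excludes a set of measure $O(\gamma^{1/2}\la\ell\ra^{-\tau/2})$. The sum converges because $\tau>2n+2$.
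\end{proof}

\begin{lemma}\label{lem:nonres}
For almost every $\lm\in K$ and all $j\ge j(\lm)$, the family $\X^j$ satisfies at $\lm$ both {\rm(A1)} and \eqref{mel}, with some $\gamma=\gamma(\lm,j)>0$. Moreover
\begin{equation}\label{second}
|\om\cdot\ell+2\mu_j-\mu_a|\ge\la\ell,j,a\ra^{-C}\qquad\text{for all }\ell\in\Z^n,\ a\in S^c\cup\{0\},
\end{equation}
with $C$ depending only on $n$.
\end{lemma}

\begin{proof}
Fix a density point $\lm$ of $K$. Let $x_a$ and $y_k$ be the classes of $J\mu_a(\lm)$ and $JM_k(\lm)$ modulo the span of the $J\om_i(\lm)$. Then $x_{-a}=-x_a$, and $x_a\sim\sum y_ka^k$ by Lemma \ref{lem:asym}. The vector $y_3$ is the class of $Jm_3$, so it is not zero. By (A2), the $y_k$ with $k\ge-5$ span at least three dimensions. In particular $x_j\notin\R y_3$ for large $j$, which is (A1) for $\X^j$.

We claim that, for large $j$,
\begin{equation}\label{three}
x_j\notin\operatorname{span}(x_a,x_b)\qquad\text{for all nonnegative }a,b\in S^c\cup\{0\}\text{ different from }j .
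\end{equation}
Otherwise take counterexamples with $j\to\infty$. Along a subsequence, each of $a,b$ is constant or tends to infinity, and either $a=b$ always or never. Pass to the quotient by the vectors with constant index. There remain $m\le3$ distinct indices tending to infinity, whose vectors are linearly dependent, while the $y_k$ still span at least $m$ dimensions.

Choose $m$ linear functionals whose values on $x_a$ have expansions with distinct leading exponents. These values are restrictions to the large integers of smooth functions $f_1(t),\dots,f_m(t)$ whose expansions can be differentiated: take Borel sums, and correct them by bumps of size $O(a^{-\infty})$. For large $t$, the Wronskians of $f_1,\dots,f_i$, $i\le m$, do not vanish, because the exponents are distinct. By Rolle's theorem, no nontrivial combination of the $f_i$ has $m$ distinct large zeros. This contradicts the linear dependence, and proves \eqref{three}.

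By \eqref{three}, each divisor \eqref{newdiv} with $k\ne0$ has a nonzero jet at $\lm$. By Lemma \ref{lem:par}-$(i)$, the points where a function vanishes and its jet does not form a null set. We discard these countably many null sets. The divisors with $k=0$ do not vanish on $K$. Now apply Lemma \ref{lem:meas} to compact subsets of the set where $\X^j$ satisfies (A1) and has no vanishing divisor. Almost every point of that set satisfies \eqref{mel} with some $\gamma>0$.

To prove \eqref{second}, take two functionals whose values on $x_a$ have leading terms $a^3$ and $a^k$, with $-5\le k\le1$. If the first is bounded on $2x_j-x_a$ as $j\to\infty$, then $a/j\to2^{1/3}$. In that case the second equals $(2-2^{k/3}+o(1))j^k$. So for large $j$ the function $g=j^6(\om\cdot\ell+2\mu_j-\mu_a)$ satisfies $|Jg(\lm)|\ge1$, for all $\ell,a$. Its $C^3$ norm is $O(\la\ell,j,a\ra^9)$. By Lemma \ref{lem:par}-$(iii)$, the sets $\{|Jg|\ge1,\ |g|\le\la\ell,j,a\ra^{-C}\}$ have summable measures if $C$ is large. The Borel--Cantelli lemma gives \eqref{second}.
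\end{proof}

\subsection{The formal solution}\label{sec:formal2}

Let $K'$ be a compact set of density points of $K$ on which $\X^j$ satisfies \eqref{mel} with a common $\gamma$. By Lemma \ref{lem:par}-$(i)$, the identities which express exactness hold to infinite order on $K'$. Put
\[
w_j:=e^{\ii\mu_j\alpha}\Psi\Phi e^{\ii jy},\qquad w_{-j}:=\bar w_j,\qquad W:=w_je^{\ii\theta}+\bar w_je^{-\ii\theta}.
\]
Then $(L+\ii\mu_j)w_j=0$ and $\Omega(\bar w_j,w_j)=\ii/j$. So $U+\e W$, with frequency $(\om,\mu_j)$, has error $O(\e^2)$.

Lemma \ref{lem:inv} applies to $\X^j$ with the frame $\pa_1U,\dots,\pa_nU,\pa_\theta W$. Suppose that the error has been reduced to $\e^kR+O(\e^{k+1})$, with $k\ge2$. By \eqref{id}, $R$ is orthogonal to this frame in the sense of Lemma \ref{lem:inv}. So we remove it by adding terms of order $\e^k$ to the torus and to $\om_1,\dots,\om_n$, and a term of order $\e^{k-1}$ to $\om_{n+1}$. By induction we get series $(U^\e,\om^\e)$ with $E_1=0$. Changes of order $\e$ in $m_3,m_1,\alpha,p$ then give $E_2=0$. Lemma \ref{lem:formal}, with $k_0=0$, yields a formal solution on $K'$ which reduces to $\X^j$ at $\e=0$.

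At order $\e^2$ the error contains only the harmonics $0,\pm2$ in $\theta$. Therefore
\begin{gather*}
U^\e=U+\e W+\e^2\big(U_{20}+U_{22}e^{2\ii\theta}+\bar U_{22}e^{-2\ii\theta}\big)+\cdots,\qquad
\om^\e=(\om,\mu_j)+\e^2(\zeta,\om_{n+1}^{(2)})+\cdots,\\
LU_{20}+\zeta\cdot\pa_\ph U=2\pa_xT_2(w_j,\bar w_j),\qquad(L+2\ii\mu_j)U_{22}=\pa_xT_2(w_j,w_j).
\end{gather*}
The pair $(U_{20},\zeta)$ is given by \eqref{sol} for the datum $\X$, which does not depend on $j$. The values of these coefficients at $\lm$ do not depend on the choice of $K'\ni\lm$. Let $M_k^{(2)}$ be the coefficient of $\e^2$ in $M_k(U^\e,\om^\e)$.

\begin{lemma}\label{lem:second}
Let $\lm$ be a density point of $K$ as in Lemma \ref{lem:nonres}. As $j\to\infty$,
\[
\zeta=O(j^2),\qquad M_k^{(2)}=O(j^5)\quad(k\ge-5),\qquad
\Big|\om_{n+1}^{(2)}-\sum_{k\ge-5}j^kM_k^{(2)}\Big|\ge\frac cj
\]
for some $c>0$.
\end{lemma}

\begin{proof}
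By Lemma \ref{lem:asym}, the oscillating factors cancel in $T_2(w_j,\bar w_j)$, which is $O(j^2)$ in every norm. Hence $U_{20}$ and $\zeta$ are $O(j^2)$ in every norm.

Let $\hat w_a:=e^{\ii M(a)\alpha}\Psi\hat g_a$ be the formal counterpart of $w_a$. Its exponential factors are treated as symbols; they cancel in all the averages below. Define the series
\[
\mathsf m(a):=a\big([\Omega(\bar{\hat w}_a,\zeta\cdot\pa_\ph\hat w_a)]+2[T_2(\hat w_a,\bar{\hat w}_a)U_{20}]\big)=\sum_k\mathsf m_ka^k .
\]
Its coefficients are fixed continuous linear functionals of $(U_{20},\zeta)$, so $\mathsf m_k=O(j^2)$.

\smallskip
\emph{The new frequency.} Take the coefficient of $\e^3e^{\ii\theta}$ in $\mF(U^\e,\om^\e)=0$, and apply $[\Omega(\bar w_j,\cdot)]$. By \eqref{id} this functional annihilates the range of $L+\ii\mu_j$. We obtain
\begin{align*}
\om_{n+1}^{(2)}={}&j\big([\Omega(\bar w_j,\zeta\cdot\pa_\ph w_j)]+2[T_2(w_j,\bar w_j)U_{20}]\big)\\
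&+j\big(2[T_2(\bar w_j,\bar w_j)U_{22}]+3[T_3(w_j,w_j,\bar w_j)\bar w_j]\big).
\end{align*}
By Lemma \ref{lem:asym}, the first line is $\sum_{k\ge-5}\mathsf m_kj^k+O(j^{-4})$.

In the second line the constant phase of $w_j$ cancels, so we may take it to be $1$. By \eqref{neu}, a Borel sum of $e^{2\ii\mu_j\alpha}\Psi\big(\rho(j)^2e^{2\ii jy}\mathsf z(j,j)\big)$ solves the equation for $U_{22}$ up to $O(j^{-\infty})$ in every norm. By \eqref{red} and \eqref{second}, it differs from $U_{22}$ by $O(j^{-\infty})$. Since $|\rho|^2=\mathsf n$, the second line has the asymptotic expansion $\mathsf s(j)$. Thus
\begin{equation}\label{om2}
\om_{n+1}^{(2)}=\sum_{k\ge-5}\mathsf m_kj^k+\mathsf s(j)+O(j^{-4}).
\end{equation}

\emph{The formal exponent.} Keep $j$ fixed, and let $L^\e$ be the linearized operator at $(U^\e,\om^\e)$. By \eqref{wkb} there is a solution, formal in $a$, of $(L^\e+\ii\Lambda^\e)h^\e=0$, where $\Lambda^\e$ depends only on the angles and $[\Lambda^\e]=\sum M_k(U^\e,\om^\e)a^k$. Multiplying $h^\e$ by the exponential of a function of the angles changes $\Lambda^\e$ by a term of zero average. We may therefore assume
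\[
h^\e=\hat w_a+\e\sum_\pm h_\pm e^{\pm\ii\theta}+\cdots,\qquad\Lambda^\e=M(a)+\e\sum_\pm\Lambda_\pm e^{\pm\ii\theta}+\cdots,
\]
where $h_\pm=e^{\ii(M(a)\pm\mu_j)\alpha}\Psi(e^{\ii ay}H_\pm)$, and $H_\pm$ is a series in decreasing powers of $a$ with $[H_\pm]_y=0$. At order $\e$,
\begin{equation}\label{hpm}
(L+\ii M(a)\pm\ii\mu_j)h_\pm+\ii\Lambda_\pm\hat w_a=2\pa_xT_2(w_{\pm j},\hat w_a).
\end{equation}
At order $\e^2$ we apply $[\Omega(\bar{\hat w}_a,\cdot)]$ and get
\begin{align}
\sum_kM_k^{(2)}a^k=\mathsf m(a)&+a\sum_\pm\big(2[T_2(\bar{\hat w}_a,\bar w_{\pm j})h_\pm]+\ii[\Lambda_\mp\Omega(\bar{\hat w}_a,h_\pm)]\big)\notag\\
&+6a[T_3(w_j,\bar w_j,\hat w_a)\bar{\hat w}_a].\label{M2}
\end{align}

We now let $j\to\infty$ in each coefficient of $a$. In the variables $(\vartheta,y)$, the leading term in $a$ of the operator acting on $H_\pm$ in \eqref{hpm} is $-3m_3a^2\pa_y$. So \eqref{hpm} is solved recursively: at each order a $y$-average gives a coefficient of $\Lambda_\pm$, and $\pa_y^{-1}$ gives a coefficient of $H_\pm$. By Lemma \ref{lem:asym} and induction, every function met in this recursion is, modulo $O(j^{-\infty})$, the product of $e^{\pm\ii jy}$ and of a function with an asymptotic expansion in powers of $j$. Its $y$-average is $O(j^{-\infty})$, and $\pa_y^{-1}$ acts on its expansion as $(\pm\ii j+\pa_y)^{-1}$.

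Hence the coefficients of $\Lambda_\pm$ are $O(j^{-\infty})$. The expansion of $e^{\mp\ii jy}H_\pm$ solves \eqref{hpm}, without the term $\Lambda_\pm$, in the ring of Laurent series in $1/a$ over Laurent series in $1/j$. In this ring the solution is unique, because the leading operator $-3m_3a^2(\pm\ii j+\pa_y)$ is invertible. The terms of $\mathsf z$ in \eqref{neu} have degree at most $1$ in $a$, and their total degrees tend to $-\infty$. So $\mathsf z(a,\pm j)$ belongs to the ring, and the solution is $2\rho(a)\rho(\pm j)\mathsf z(a,\pm j)$. Substituting in \eqref{M2}, we find
\begin{equation}\label{M2b}
M_k^{(2)}-\mathsf m_k\sim P_k(j)\qquad\text{for every }k .
\end{equation}

Lemma \ref{lem:P}-$(ii)$ now gives $M_k^{(2)}=O(j^5)$ for $k\ge-5$. By \eqref{om2} and \eqref{M2b},
\[
\om_{n+1}^{(2)}-\sum_{k\ge-5}j^kM_k^{(2)}=\mathsf s(j)-\sum_{k\ge-5}j^kP_k(j)+O(j^{-4}).
\]
Modulo $O(j^{-4})$ the right hand side is a Laurent polynomial in $j$. Its coefficient of $j^{-1}$ is $\mathfrak s(\X)\ne0$, so its degree is at least $-1$. This is the required lower bound.
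\end{proof}

\begin{lemma}\label{lem:rank}
For $\lm$ as in Lemma \ref{lem:second} and $j$ large, the formal solution satisfies {\rm(A2)} at $(\lm,0)$, with $n+1$ in place of $n$ and with jets taken in $(\lm,\e)$.
\end{lemma}

\begin{proof}
Among $\om_1,\dots,\om_n$ and the $M_k$, $k\ge-5$, choose $e_1,\dots,e_m$ whose $\lm$-jets at $(\lm,0)$ form a basis of the space in (A2). Then $m\ge n+3$, and the choice does not depend on $j$. The full jets of the $e_i$ in $(\lm,\e)$ are independent as well. It suffices to show that the full jet of
\[
g:=\om_{n+1}^\e-\sum_{k\ge-5}j^kM_k(U^\e,\om^\e)
\]
is not of the form $\sum t_iJe_i$.

Suppose that it is. At $\e=0$ the $\lm$-jet of $g$ is $O(j^{-7})$, by Lemma \ref{lem:asym} and $M_{-6}=0$. Hence $t_i=O(j^{-7})$. By Lemma \ref{lem:second}, $\pa_\e^2e_i=O(j^5)$. So $\pa_\e^2g=O(j^{-2})$, which contradicts the lower bound of Lemma \ref{lem:second}.
\end{proof}

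\noindent
{\bf Proof of Proposition \ref{prop:add}.}
For every large $j$, the conclusions of Lemmas \ref{lem:nonres} and \ref{lem:rank} hold on a subset of $K$ of positive measure. In it choose a compact set $K'$ of positive measure as in section \ref{sec:formal2}. Apply Theorem \ref{thm:NM} to the formal solution on $K'$. For $\e\in[\delta,2\delta]$ the families $\X^\delta(\cdot,\e)$ are $O(\delta)$-close to $\X^j$, with all derivatives in $\lm$.

Let $K^\delta\subset K'\times[\delta,2\delta]$ be the compact set where $\X^\delta$ satisfies \eqref{mel} with $\gamma=\delta^3$. There $\X^\delta$ is exact. By Lemma \ref{lem:meas} and Fubini's theorem, $|K^\delta|>0$ for small $\delta$. Conditions (A1)--(A3) are open, and the formal solution satisfies them on $K'\times\{0\}$. So they hold on $K^\delta$ for small $\delta$.

Finally, $\pa_1U,\dots,\pa_nU,w_j,\bar w_j$ are independent at each $\ph$. Hence $(\ph,z)\mapsto U+zw_j+\bar z\bar w_j$ is an embedding for small $z\in\mathbb C$. Thus $U+\e W$ separates $(\ph,\theta)$ and $(\ph',\theta')$ by at least $c(|\ph-\ph'|+\e|\theta-\theta'|)$ in $L^2(\T)$. Since $U^\delta-U-\e W$ has Lipschitz constant $O(\delta^2)$, (A4) follows. \qed

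\section{The infinite-dimensional tori}

\noindent
{\bf Proof of Theorem \ref{thm2}.}
In the construction of $\mathcal C$, let the sets $K$ vary so slowly that Proposition \ref{prop:start} applies at every scale. Then $U_\xi$ belongs to an admissible family. Let $K_\nu$ be the intersection of $K_\e$ with a small closed ball about its parameter. This set has positive measure, and its tori and frequencies satisfy $(ii)$ with $\eta/2$.

Apply Proposition \ref{prop:add} repeatedly. We get increasing sites $j_n\in\mathcal J$, $n>\nu$, and families with tori $U_n$ and frequencies $\om^n\in\R^n$, admissible on compact sets $K_n$, with $K_{n+1}\subset K_n\times\R$. By compactness, there is $\eta_n>0$ such that, on $K_n$,
\[
|\om^n\cdot\ell|\ge\eta_n\quad\text{for }0<|\ell|\le n,\qquad
\|U_n(\ph)-U_n(\ph')\|_{L^2}\ge\eta_n\quad\text{for }|\ph-\ph'|\ge1/n .
\]
At step $n$ we first choose $j_{n+1}$ so large that $|\mu_{j_{n+1}}/j_{n+1}^3-m_3|\le2^{-n}$. We then choose $\delta$ so small that the torus (in $C^0(\T^{n+1};H^{s+n})$), the vector $(\om^n,\mu_{j_{n+1}})$ and $m_3$ change by at most
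\[
2^{-n-3}\min\big(\eta,1,\min_{\nu\le k\le n}\eta_k/k\big).
\]

The inverse limit of the nonempty compact sets $K_n$ is nonempty. Fix one of its points. Along it, the $U_n$ converge uniformly on $\T^\N$, in every Sobolev norm, to a continuous map $U_\infty$. The $\om^n$, extended by zeros, converge componentwise to some $\om^\infty$. Assertions $(ii)$ and $(iii)$ hold by construction.

For each $n$, the two lower bounds above persist in the limit with $\eta_n/2$ in place of $\eta_n$. Hence $\om^\infty$ is rationally independent and $U_\infty$ is injective. Since $U_\infty$ is uniformly continuous, the solutions $U_n(\ph+\om^nt)$ converge to $u(t):=U_\infty(\ph+\om^\infty t)$ in every Sobolev norm, locally uniformly in $t$. Passing to the limit in the integral form of \eqref{kdv} gives $(i)$.

The solution $u$ is almost periodic, being a continuous function of a linear flow on $\T^\N$. Since $U_\infty$ is a homeomorphism onto its image, each $e^{\ii\om_k^\infty t}$ is a continuous function of $u(t)$. If $u$ were quasi-periodic, all the $\om_k^\infty$ would therefore lie in one finitely generated subgroup of $\R$. This contradicts their rational independence. \qed

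\end{document}
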